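\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\begin{center}
{\large\bf Minimal sets and invariant measures of the diagonal group\\
on quotients of $\SL_n(\C)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification:
Primary 37A17; Secondary 22E40, 37B10.}}

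\section{Introduction}

Rigidity of diagonal actions of rank at least two first appeared in the work
of Cassels and Swinnerton-Dyer \cite{CS} on products of three linear forms,
and in that of Furstenberg \cite{Fu} on multiplication by $2$ and by $3$ on
the circle. The invariant measures of such actions on homogeneous spaces were
studied by Katok and Spatzier \cite{KS}, and a conjectural description of
them was given by Margulis \cite{Mar}. The present paper deals with the case
of the group $\SL_n(\C)$.

Fix $n\ge3$, put $G=\SL_n(\C)$, and let $A$ be the subgroup of diagonal
matrices with positive real diagonal entries. This is a maximal connected
$\R$-split torus of $G$, of dimension $n-1$. For a lattice $\Gamma$ of $G$,
we let $G$ act on $\Gamma\backslash G$ on the right. A non-empty closed
$A$-invariant set is \emph{minimal} if each of its $A$-orbits is dense in it.
A probability measure is \emph{homogeneous} if it is invariant under a closed
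subgroup of $G$ and supported on one closed orbit of that subgroup.

An example of Rees (see \cite[\S5]{LW}) shows that an ergodic measure can
fail to be homogeneous because of a factor of rank one. The conjecture of
Margulis \cite[\S1.1]{Mar} says that there is no other reason. For an
$A$-invariant ergodic probability measure $\nu$ on $\Gamma\backslash G$, it
asserts in particular that one of the following holds:
\begin{itemize}
\item[(a)] $\nu$ is homogeneous;
\item[(b)] some point of the support of $\nu$ has a closed orbit under a
closed connected subgroup $F\supseteq A$ which admits a quotient where the
image of $A$ has dimension one.
\end{itemize}
Much is known when some element of $A$ acts with positive entropy, by the
work of Einsiedler, Katok and Lindenstrauss \cite{EKL,EL}.

The companion conjecture on orbit closures has counterexamples, due to
Maucourant \cite{Mau}, Shapira \cite{Sh}, Lindenstrauss and Shapira
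\cite{LS}, and Tomanov \cite{To}. The result closest to ours is that of Wang
and Wei \cite{WW}. They found, in
$\mathrm{Sp}_{2m}(\R)/\mathrm{Sp}_{2m}(\Z)$, bounded orbits of a Cartan
subgroup whose closures cannot be covered by countably many orbits of proper
closed subgroups. Results of this kind do not decide the question for
measures, since the invariant measures on an orbit closure may live on a much
smaller part of it. This cannot happen on a minimal set, and our main result
provides a minimal set with the property of Wang and Wei.

Let $L\subset\C$ be a quadratic extension of $\Q(i)$, let $\cO_L$ be its ring
of integers, and let $\tau$ be its non-trivial automorphism over $\Q(i)$.
Denote by $\Gamma_L$ the group of matrices in $\SL_n(\cO_L)$ which preserve
the Hermitian form $\sum_{r=1}^n z_rw_{n+1-r}^\tau$ on $L^n$. It is an
arithmetic subgroup of an isotropic simple group over $\Q(i)$ whose group of
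complex points is $G$. By the theorems of Borel and Harish-Chandra \cite{BH},
it is a lattice of $G$, and $\Gamma_L\backslash G$ is not compact.

\begin{theorem}\label{minimal}
Let $n\ge3$ be odd, let $L$ be any quadratic extension of $\Q(i)$, and let
$\Gamma$ be a lattice of $G$ commensurable with $\Gamma_L$. Then
$\Gamma\backslash G$ contains a compact minimal set $X$ for $A$ which is not
contained in any countable union of orbits of proper closed subgroups of $G$.
\end{theorem}

The orbits in this statement need not be closed. The theorem has the
following consequence for measures.

\begin{theorem}\label{measure}
Under the same hypotheses, there is an $A$-invariant ergodic probability
measure $\nu$ on $\Gamma\backslash G$, with compact support, which is not
homogeneous. Moreover, no point of its support has a closed orbit under a
proper closed subgroup of $G$ containing $A$. Thus neither {\rm(a)} nor
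{\rm(b)} holds for $\nu$.
\end{theorem}

So the conjecture fails for $\SL_3(\C)$, and for simple groups of arbitrarily
large rank. It would still fail if (b) were weakened to allow every proper
closed subgroup $F\supseteq A$. Our construction needs both the number $i$
and the parity of $n$. It does not apply to $\SL_n(\Z)\backslash\SL_n(\R)$,
and it says nothing about Littlewood's conjecture.

The set $X$ is built from solutions of the discrete Moutard equation, a
linear equation on $\Z^n$ studied by Nimmo and Schief \cite{NS} (see also
\cite{BS}). These solutions are Laurent series in a variable $T$, obtained by
iterating a rule which involves the substitution $T\mapsto-T^2$. The rule
resembles the recursion for the Rudin--Shapiro polynomials \cite{Ru}. In
positive characteristic, series with a similar self-similarity were used by
Adiceam, Nesharim and Lunnon \cite{ANL} and by Lai and Sprang \cite{LaS} to
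disprove the $t$-adic Littlewood conjecture, and Huang and Shi \cite{HS}
constructed bounded diagonal orbits which are not closed. Here the
coefficients of the equation remain fourth roots of unity at each step. This
allows us to work in characteristic zero and to replace $T$ by a unit of $L$.

The doubling rule is given in Section 2, and its limits are studied in
Section 3. In Section 4, we attach to these limits a compact invariant subset
of $\Gamma\backslash G$. Section 5 shows that certain points of this subset
differ by an elementary matrix and a diagonal one. Both theorems are deduced
from this in Section 6.

\medskip\noindent{\bf Notation.}
From now on $n\ge3$ is odd. We put $\mu_4=\{\pm1,\pm i\}$, denote by
$e_1,\dots,e_n$ the canonical basis of $\Z^n$, and put $\one=e_1+\dots+e_n$.
For $m=(m_1,\dots,m_n)\in\Z^n$, we write $s(m)=m_1+\dots+m_n$ and
$\|m\|=\max_j|m_j|$. The constants implied by the symbol $O$ depend only
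on $n$.

\section{A doubling construction}

A \emph{pattern} is a family $x$ of functions $x_{jk}\colon\Z^n\to\mu_4$,
indexed by the ordered pairs of distinct integers $j,k\in\{1,\dots,n\}$,
such that
\[
x_{kj}(m)=-x_{jk}(m)\quad\text{and}\quad x_{jk}(m+\one)=x_{jk}(m).
\]
A function $\psi$ from $\Z^n$ to a commutative ring containing $\Z[i]$ is a
\emph{solution} for $x$ if
\begin{equation}\label{moutard}
\psi(m+e_j+e_k)-\psi(m)=x_{jk}(m)\bigl(\psi(m+e_k)-\psi(m+e_j)\bigr)
\end{equation}
for all $m\in\Z^n$ and all $j\ne k$.

For $m\in\Z^n$, let $m^-$ and $m^+$ be the points obtained by rounding the
coordinates of $m/2$ down and up respectively. Then
\begin{equation}\label{round}
m=m^-+m^+,\qquad (m+\one)^-=m^+,\qquad (m+\one)^+=m^-+\one .
\end{equation}
Define
\[
\epsilon(m)=(-1)^{s(m^+)}\,i^{\,s(m)^2}\quad\text{and}\quad
\kappa_k(m)=i\,(-1)^{m_k+s(m)}.
\]
When $m$ is replaced by $m+e_k$, the first factor of $\epsilon(m)$ is
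multiplied by $(-1)^{m_k+1}$ and the second by $i(-1)^{s(m)}$. When $m$ is
replaced by $m+\one$, they are multiplied by $(-1)^{s(m)+1}$ and by
$i(-1)^{s(m)}$, because $n$ is odd. Hence
\begin{equation}\label{eps}
\epsilon(m)=\kappa_k(m)\,\epsilon(m+e_k)\quad\text{and}\quad
\epsilon(m+\one)=-i\,\epsilon(m).
\end{equation}
Given a pattern $x$, we put
\begin{equation}\label{double}
x^*_{jk}(m)=
\begin{cases}
\kappa_k(m)\,x_{jk}(m^+)&\text{if $m_j$ and $m_k$ are both even,}\\
\kappa_k(m)\,x_{jk}(m^-)&\text{if $m_j$ and $m_k$ are both odd,}\\
-\kappa_k(m)&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lemma}\label{doubling}
The family $x^*$ is a pattern. If $\psi$ is a solution for $x$ and $c$ is any
element of the ring in which it takes its values, then
\[
\psi^*(m)=\epsilon(m)\bigl(\psi(m^-)+c\,\psi(m^+)\bigr)
\]
is a solution for $x^*$.
\end{lemma}

\begin{proof}
Fix $m$ and $j\neq k$, and put $\delta=(-1)^{m_j+m_k}$. Since
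$\kappa_j(m)=\delta\kappa_k(m)$, we have $x^*_{kj}(m)=-x^*_{jk}(m)$. Since
$n$ is odd, we have $\kappa_k(m+\one)=\kappa_k(m)$, and then \eqref{round}
gives $x^*_{jk}(m+\one)=x^*_{jk}(m)$. So $x^*$ is a pattern.

Let $\chi_0,\chi_j,\chi_k,\chi_{jk}$ be the values of the function
$p\mapsto\psi(p^-)+c\,\psi(p^+)$ at the vertices $m$, $m+e_j$, $m+e_k$,
$m+e_j+e_k$ of a unit square. By \eqref{eps} and the relation
$\kappa_k(m+e_j)=-\kappa_k(m)$, we have
$\epsilon(m+e_j+e_k)=\delta\epsilon(m)$ and
$\epsilon(m+e_j)=\delta\epsilon(m+e_k)$. The equation to be proved for
$\psi^*$ is therefore
\begin{equation}\label{goal}
\kappa_k(m)(\delta\chi_{jk}-\chi_0)=x^*_{jk}(m)(\chi_k-\delta\chi_j).
\end{equation}
Suppose that $m_j$ and $m_k$ are even. As $p$ runs through the square, $p^-$
is constant and $p^+$ runs through the parallel unit square based at $m^+$.
Thus $\chi_{jk}-\chi_0=x_{jk}(m^+)(\chi_k-\chi_j)$, which is \eqref{goal}. If
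$m_j$ and $m_k$ are odd, the same holds with the roles of $p^-$ and $p^+$
exchanged. In the remaining case, $p^-$ varies in only one of the two
directions of the square and $p^+$ varies only in the other. Then
$\chi_{jk}+\chi_0=\chi_j+\chi_k$, which is again \eqref{goal}.
\end{proof}

Let $\cF$ be the set of series $\sum_{r\ge0}c_rT^{-r}$ with $c_0\in\mu_4$ and
$c_r\in\mu_4\cup\{0\}$ for $r\ge1$. A \emph{system} is a tuple
$\omega=(x,f_1,\dots,f_n)$, where $x$ is a pattern and where each $f_l$ is a
function from $\Z^n$ to $\cF$, such that $f_l(m+\one)=f_l(m)$ and such that
\[
\psi_l(m)=T^{m_l}f_l(m)
\]
is a solution for $x$ with values in $\Z[i]((T^{-1}))$.

\begin{proposition}\label{exist}
There exists a system. Moreover, if $x$ is the pattern of a system, then so
is $x^*$.
\end{proposition}

\begin{proof}
Consider the constant pattern with $x_{jk}=1$ for $j<k$. A function
$m\mapsto\lambda_1^{m_1}\cdots\lambda_n^{m_n}$ is a solution for it as soon
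as $(\lambda_j-1)(\lambda_k+1)=0$ whenever $j<k$. We obtain a system by
taking for $\psi_l$ the function with $\lambda_j=1$ for $j<l$,
$\lambda_l=(-1)^{n-l}T$, and $\lambda_j=-1$ for $j>l$.

Now start from any system, and write $\psi_l(m;T)$ to display the variable.
By Lemma \ref{doubling}, the function
\[
\psi_l^*(m;T)=\epsilon(m)
\bigl(\psi_l(m^-;-T^2)-iT^{-1}\psi_l(m^+;-T^2)\bigr)
\]
is a solution for $x^*$. The first term in the parentheses involves only even
powers of $T$ and has degree $2m_l^-$. The second involves only odd powers
and has degree $2m_l^+-1$. These two degrees are $m_l$ and $m_l-1$ in some
order, so $T^{-m_l}\psi_l^*(m;T)$ belongs to $\cF$. Finally, since
$\psi_l(m+\one;T)=T\psi_l(m;T)$, the formulas \eqref{round} and \eqref{eps}
give
\[
\psi_l^*(m+\one;T)
=-i\epsilon(m)\bigl(\psi_l(m^+;-T^2)+iT\psi_l(m^-;-T^2)\bigr)
=T\psi_l^*(m;T).
\]
Thus the functions $T^{-m_l}\psi_l^*(m;T)$ complete $x^*$ to a system.
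\end{proof}

\section{The set of limit systems}

A pattern, or a system, is described by countably many elements of
$\mu_4\cup\{0\}$, subject to conditions each of which involves finitely many
of them. So the set $\cP$ of patterns and the set $\cS$ of systems are
compact and metrizable for the product topology. For $p\in\Z^n$, we denote by
$\sigma^p$ the translation which replaces the variable $m$ by $m+p$ in all
the functions $x_{jk}$ and $f_l$. It is a homeomorphism of $\cP$ and of
$\cS$.

Put $x^{(0)}=x$ and $x^{(r+1)}=(x^{(r)})^*$ for $r\ge0$, and define
\[
\cP_r=\{\,\sigma^p(x^{(r)})\ ;\ x\in\cP,\ p\in\Z^n\,\}.
\]
By \eqref{double}, the map $x\mapsto x^*$ is continuous and
$(\sigma^px)^*=\sigma^{2p}(x^*)$. Only finitely many $p$ are therefore needed
in this definition, and $\cP_r$ is compact. The sets $\cP_r$ decrease with
$r$, and each contains the pattern of a system by Proposition \ref{exist}.
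Consequently the set $\cS_\infty$ of systems whose pattern lies in every
$\cP_r$ is non-empty, compact and stable under translations.

\begin{lemma}\label{values}
Let $x$ be a pattern, let $r\ge0$, let $j\ne k$ and let $m\in\Z^n$.
\begin{itemize}
\item[\rm(i)] If $m_j\not\equiv m_k \pmod{2^r}$, then $x^{(r)}_{jk}(m+2^rq)$
is independent of $q\in\Z^n$.
\item[\rm(ii)] If $m_j\equiv m_k \pmod{2^r}$, there exist $\zeta\in\mu_4$ and
$m'\in\Z^n$ such that $x^{(r)}_{jk}(m+2^rq)=\zeta\,x_{jk}(m'+q)$ for all
$q\in\Z^n$.
\item[\rm(iii)] The function $x^{(2)}_{jk}$ takes at least three values.
\end{itemize}
\end{lemma}

\begin{proof}
We prove (i) and (ii) by induction on $r$, the case $r=0$ being trivial. Let
$r\ge1$. The number $\kappa_k(m+2^rq)$ and the parities of the coordinates of
$m+2^rq$ do not depend on $q$. If $m_j-m_k$ is odd, (i) follows at once from
\eqref{double}. If it is even, we have
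\[
(m+2^rq)^\pm=m^\pm+2^{r-1}q\quad\text{and}\quad
m_j^\pm-m_k^\pm=(m_j-m_k)/2,
\]
so \eqref{double} reduces both statements to the case of $r-1$. For (iii),
the formula \eqref{double} shows that $x^{(2)}_{jk}$ takes the values $i$,
$-i$ and $-1$ at the points $e_j$, $e_k$ and $2e_j$.
\end{proof}

We say that two patterns $x$ and $x'$ \emph{agree off the wall} $(j,k)$ if
$x_{ab}(m)=x'_{ab}(m)$ except possibly when $\{a,b\}=\{j,k\}$ and $m_j=m_k$.

\begin{proposition}\label{three}
Let $\omega_0\in\cS_\infty$ and let $j\ne k$. The closure of the set of
translates of $\omega_0$ contains three systems whose patterns $x,x',x''$
agree off the wall $(j,k)$, and for which $x_{jk}(0)$, $x'_{jk}(0)$ and
$x''_{jk}(0)$ are distinct.
\end{proposition}

\begin{proof}
Let $r$ be large and put $N=\lfloor2^r/n\rfloor$. After a translation, we may
assume that the pattern of $\omega_0$ is $y^{(r+2)}$ for some pattern $y$.
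Define $p\in\Z^n$ by $p_l=lN$ for $l\ne k$ and $p_k=jN$. By Lemma
\ref{values} (ii), applied to $y^{(2)}$, and by Lemma \ref{values} (iii),
there are three points $q\in\Z^n$ for which the numbers
$y^{(r+2)}_{jk}(p+2^rq)$ are distinct. Consider the three corresponding
systems $\sigma^{p+2^rq}\omega_0$.

If $a\ne b$ and $\{a,b\}\ne\{j,k\}$, the distance from $p_a-p_b$ to $2^r\Z$
is at least $N$. So, for $\|m\|<N/2$ and $a\neq b$, the congruence
$p_a+m_a\equiv p_b+m_b\pmod{2^r}$ holds only when $\{a,b\}=\{j,k\}$ and
$m_j=m_k$. By Lemma \ref{values} (i), the three patterns agree off the wall
$(j,k)$ in the region $\|m\|<N/2$. We conclude by letting $r$ tend to
infinity along a sequence for which the three systems converge.
\end{proof}

\section{A compact invariant set}

The group of units of $L$ has rank one and that of $\Q(i)$ is finite. So
there is a unit $t$ of $L$, of infinite order, with $tt^\tau=1$. Its
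conjugates have absolute values $|t|^{\pm1}$, hence $|t|\neq1$ by Kronecker's
theorem. Replacing $t$ by a power, we assume that $|t|$ is large in terms
of $n$.

We extend each $z=(z_1,\dots,z_n)\in L^n$ to a sequence indexed by $\Z$
through the rule $z_{r+n}=tz_r$, and we define
\begin{equation}\label{form}
h(z,w)=\sum_{r=1}^n\bigl(z_{r-1}w_r^\tau-z_rw_{r-1}^\tau\bigr)
      =\sum_{r=1}^n(z_{r-1}-z_{r+1})\,w_r^\tau .
\end{equation}
The two sums are equal because their terms have period $n$ in $r$. The form
$h$ is skew-Hermitian with respect to $\tau$. Let $U$ be the group of
matrices in $\GL_n(\cO_L)$ which preserve $h$, and put
$\Lambda=G\cap\C^\times U$.

\begin{lemma}\label{group}
The group $\Lambda$ is commensurable with a conjugate of $\Gamma_L$ in $G$.
The group $U$ contains the map
\[
C\colon(z_1,\dots,z_n)\longmapsto(z_2,\dots,z_n,tz_1)
\]
and, for each $c\in\Z[i]$, the map $B_c$ which replaces $z_2$ by
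$z_2+c(z_3-z_1)$ and leaves the other coordinates unchanged.
\end{lemma}

\begin{proof}
If $h(z,w)=0$ for all $w$, then $z_{r+2}=z_r$ for all $r$, so that
$t^2z=z$ and $z=0$. Thus $h$ is non-degenerate. The vectors supported on the
indices $2,4,\dots,n-1$ form a totally isotropic subspace. Therefore $L^n$ is
the orthogonal sum of $(n-1)/2$ hyperbolic planes and of a line $Lz$, and the
Hermitian form $h/h(z,z)$ is equivalent over $L$ to the one which defines
$\Gamma_L$. It follows that $U\cap G$ is commensurable with a conjugate of
$\Gamma_L$.

Let $E$ be the finitely generated group of units of $L$ of relative norm $1$.
The group $U$ contains the scalars from $E$, and its determinants lie in $E$.
So $E\,(U\cap G)$ has index at most $[E:E^n]$ in $U$, and $U\cap G$ has
finite index in $\Lambda$.

The maps $C$ and $B_c$ belong to $\GL_n(\cO_L)$. The first preserves $h$ by
periodicity of the terms in \eqref{form}. The part of $h(z,w)$ which involves
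$z_2$ or $w_2$ is $(z_1-z_3)w_2^\tau+z_2(w_3-w_1)^\tau$. It is unchanged by
$B_c$ because $c^\tau=c$.
\end{proof}

We identify $\Lambda\backslash G$ with $\C^\times U\backslash\GL_n(\C)$ and
write $[g]$ for the class of $g\in\GL_n(\C)$. The whole group $\GL_n(\C)$
then acts on the right, the scalars acting trivially.

A \emph{chain} is a sequence $v=(v_r)_{r\in\Z}$ in $\Z^n$ such that
$v_{r+1}-v_r\in\{e_1,\dots,e_n\}$ and $v_{r+n}=v_r+\one$ for all $r$. For
$m\in\Z^n$, we denote by $v(m)$ the chain with $v_r=m+e_1+\dots+e_r$ for
$0\le r\le n$.

From now on, all series are evaluated at $T=t$. An element of $\cF$ then
differs from its constant term by at most $1/(|t|-1)$. For a system $\omega$
and a chain $v$, we define
\[
\Psi(\omega,v)=\bigl(\psi_l(v_r)\bigr)_{1\le r,l\le n}
\quad\text{and}\quad
\Theta(\omega)=\Psi(\omega,v(0)),
\]
where $r$ is the row index. With
$D(m)=\operatorname{diag}(t^{m_1},\dots,t^{m_n})$, the definitions give
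\begin{equation}\label{shift}
\Psi(\omega,v(m))=\Theta(\sigma^m\omega)\,D(m).
\end{equation}

\begin{lemma}\label{chains}
Let $\omega$ be a system and let $v,w$ be chains.
\begin{itemize}
\item[\rm(i)] There exists $\gamma\in U$ with
$\Psi(\omega,w)=\gamma\,\Psi(\omega,v)$.
\item[\rm(ii)] Suppose that $v$ and $w$ lie in the half-space $m_j\ge m_k$,
and that $\omega'$ is a system whose pattern agrees with that of $\omega$ off
the wall $(j,k)$. Then the same matrix $\gamma$ can be used for $\omega$ and
for $\omega'$.
\end{itemize}
\end{lemma}

\begin{proof}
Shifting the indices of $v$ by one multiplies $\Psi(\omega,v)$ on the left by
$C^{\pm1}$, since $\psi_l(m+\one)=t\psi_l(m)$. Next, write $v_1=m$,
$v_2=m+e_a$ and $v_3=m+e_a+e_b$. We obtain another chain by replacing
$v_{2+rn}$ with $m+e_b+r\one$ for each $r\in\Z$. By \eqref{moutard}, this
\emph{flip} multiplies $\Psi(\omega,v)$ on the left by $B_c$, where
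$c=x_{ab}(m)^{-1}\in\mu_4$.

The hyperplanes on which some difference $y_a-y_b$ is an integer cut
$\R^n/\R\one$ into simplices, the alcoves of type $\tilde A_{n-1}$. The
points of $\Z^n$ above the vertices of an alcove form a chain, and this
identifies the alcoves with the chains up to a shift of indices. The flip
just described passes to the adjacent alcove across the hyperplane
$y_a-y_b=m_a-m_b$. Join the alcoves of $v$ and $w$ by a generic segment. The
hyperplanes which it crosses provide a sequence of shifts and flips leading
from $v$ to $w$, and (i) follows from Lemma \ref{group}.

Under the hypothesis of (ii), the segment does not cross the hyperplane
$y_j=y_k$. So the flips involve only values at which the two patterns agree.
\end{proof}

Let $\Delta$ denote the group of all diagonal matrices in $\GL_n(\C)$.

\begin{proposition}\label{compact}
The map $\Theta$ is continuous from $\cS$ to $\GL_n(\C)$. For each
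$\omega\in\cS$ and $m\in\Z^n$, we have
\begin{equation}\label{equiv}
[\Theta(\sigma^m\omega)]=[\Theta(\omega)]\,D(m)^{-1}.
\end{equation}
The set
$Y=\{\,[\Theta(\omega)]\,d\ ;\ \omega\in\cS_\infty,\ d\in\Delta\,\}$ is a
non-empty compact $\Delta$-invariant subset of $\Lambda\backslash G$.
\end{proposition}

\begin{proof}
The series in $\cF$ converge uniformly at $t$, so $\Theta$ is continuous.
With $v=v(0)$, the entry $(r,l)$ of $t^{-1}\Theta(\omega)$ is $f_l(v_r)$ if
$l\le r$, and $t^{-1}f_l(v_r)$ if $l>r$. This matrix therefore differs by
$O(|t|^{-1})$ from a lower triangular matrix whose non-zero entries lie in
$\mu_4$ and whose diagonal has no zero. Its determinant has absolute value
$1+O(|t|^{-1})$, so it is invertible.

The formula \eqref{equiv} follows from \eqref{shift} and Lemma \ref{chains}
(i). Since $|t|>1$, there is a compact subset $K$ of $\Delta$ with
$\Delta=D(\Z^n)K$. By \eqref{equiv}, the set $Y$ is then a continuous image
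of $\cS_\infty\times K$.
\end{proof}

\section{Comparison of two systems}

In this section, we fix distinct indices $j$ and $k$. For $\xi\in\C$, let
$u(\xi)$ be the matrix with $1$ on the diagonal, with $\xi$ in row $k$ and
column $j$, and with $0$ elsewhere.

\begin{proposition}\label{compare}
Let $\omega$ and $\omega'$ be systems whose patterns $x$ and $x'$ agree off
the wall $(j,k)$. Then there exist $d\in\Delta$ and $\xi\in\C$ such that
\[
[\Theta(\omega')]=[\Theta(\omega)]\,u(\xi)\,d
\quad\text{and}\quad
\xi=\rho\,\bigl(x_{jk}(0)-x'_{jk}(0)\bigr)+O(|t|^{-1}),
\]
where $\rho\in\mu_4$ depends only on $\omega$, $j$ and $k$.
\end{proposition}

\begin{proof}
Let $H$ be the set of $m\in\Z^n$ with $m_j\ge m_k$. By Lemma \ref{chains} and
Proposition \ref{compact}, all the matrices $\Psi(\omega,v)$ and
$\Psi(\omega',v)$ are invertible, and
\[
g=\Psi(\omega,v)^{-1}\Psi(\omega',v)
\]
is the same for all chains $v$ contained in $H$. Lemma \ref{chains} (i) gives
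$[\Theta(\omega')]=[\Theta(\omega)]\,g$.

The chain $v(m)$ lies in $H$ whenever $m_j>m_k$. For these $m$, the formula
\eqref{shift} yields
\[
D(m)\,g\,D(m)^{-1}=\Theta(\sigma^m\omega)^{-1}\,\Theta(\sigma^m\omega').
\]
The right side is bounded because $\Theta(\cS)$ is a compact subset of
$\GL_n(\C)$. The entry $(a,b)$ of the left side is $t^{m_a-m_b}g_{ab}$. On
the region $m_j>m_k$, the difference $m_a-m_b$ is bounded above only if $a=b$
or $(a,b)=(k,j)$. All other entries of $g$ thus vanish, and $g=u(\xi)d$ for
some $\xi\in\C$ and some $d=\operatorname{diag}(d_1,\dots,d_n)\in\Delta$.

It remains to estimate $\xi$. Each point of $H$ lies on a chain contained in
$H$, for instance one which leaves that point in the direction $e_j$.
Comparing the $j$-th columns in $\Psi(\omega',v)=\Psi(\omega,v)g$, we get
$\psi_j'=d_j(\psi_j+\xi\psi_k)$ on $H$. Evaluate this at $p=e_j$ and at
$q=e_j+e_k$, and divide by $t$. The result is
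\begin{align*}
f_j'(p)&=d_jf_j(p)+d_j\xi\,t^{-1}f_k(p),\\
f_j'(q)&=d_jf_j(q)+d_j\xi\,f_k(q).
\end{align*}
As a linear system in $d_j$ and $d_j\xi$, this has bounded coefficients and a
determinant of absolute value $1+O(|t|^{-1})$. Hence $d_j\xi=O(1)$, and the
first equation gives $|d_j|=1+O(|t|^{-1})$. So $\xi=O(1)$. Dividing the
second equation by the first, we find
\begin{equation}\label{ratio}
\frac{f_j'(q)}{f_j'(p)}
=\frac{f_j(q)}{f_j(p)}+\xi\,\frac{f_k(q)}{f_j(p)}+O(|t|^{-1}).
\end{equation}
On the other hand, the equation \eqref{moutard} for $\psi_j$ at $m=0$ reads
\[
tf_j(q)-f_j(0)=x_{jk}(0)\bigl(f_j(e_k)-tf_j(p)\bigr).
\]
Thus $f_j(q)/f_j(p)=-x_{jk}(0)+O(|t|^{-1})$, and likewise for $\omega'$.
Substituting in \eqref{ratio}, we obtain the required estimate, where $\rho$
is the quotient of the constant term of $f_j(p)$ by that of $f_k(q)$.
\end{proof}

\section{Minimal sets and their measures}

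The compact set $Y$ of Proposition \ref{compact} contains a minimal set for
$A$. We show that any such set has the property stated in Theorem
\ref{minimal}. The first step uses a familiar device, the contraction of root
subgroups by elements of $A$ (compare with \cite{LW}).

\begin{lemma}\label{pairs}
Let $X\subseteq Y$ be minimal for $A$, let $j\neq k$, and let $u$ be as in
Section 5. There exist $z\in X$ and complex numbers $\xi',\xi''$, linearly
independent over $\R$, such that $z\,u(\xi')$ and $z\,u(\xi'')$ belong
to $X$.
\end{lemma}

\begin{proof}
Let $M$ be the compact group of diagonal matrices whose diagonal entries have
absolute value $1$. Since $\Delta=\C^\times MA$, the compact set $XM$ is
invariant under $\Delta$. It contains $[\Theta(\omega_0)]$ for some
$\omega_0\in\cS_\infty$. By \eqref{equiv} and the continuity of $\Theta$, it
also contains $[\Theta(\omega)]$, $[\Theta(\omega')]$ and
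$[\Theta(\omega'')]$, where $\omega,\omega',\omega''$ are the systems given
by Proposition \ref{three}.

Apply Proposition \ref{compare} to the pairs $(\omega,\omega')$ and
$(\omega,\omega'')$. Three distinct elements of $\mu_4$ are never collinear.
As $|t|$ is large, the two resulting values of $\xi$ are linearly independent
over $\R$. Now move each of the three points into $X$ by an element of $M$.
Conjugation by an element of $M$ multiplies the parameter of $u$ by a
non-zero constant. So we obtain three points of $X$ of the form
\[
z,\qquad z\,u(\xi')\,d',\qquad z\,u(\xi'')\,d'',
\]
with $d',d''\in\Delta$ and with $\xi',\xi''$ linearly independent over $\R$.

Choose a sequence $(a_r)$ in $A$ such that $a_r^{-1}u(\xi')a_r$ tends to the
identity. Passing to a subsequence, we may assume that $za_r$ tends to a
point $y\in X$. Then the points
\[
z\,u(\xi')\,d'a_r=(za_r)\bigl(a_r^{-1}u(\xi')a_r\bigr)d'
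\]
of $X$ tend to $yd'$. So the minimal sets $X$ and $Xd'$ meet, and they are
equal. This gives $z\,u(\xi')\in X$. The same argument applies to $\xi''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
We first treat the lattice $\Lambda$. Let $X\subseteq Y$ be minimal for $A$,
and suppose that it is covered by countably many orbits $yF$ of proper closed
subgroups $F$ of $G$. For each of these orbits, $F$ is a countable union of
compact sets $Q$ with the following property: the map $g\mapsto yg$ is
injective on $QV$ for some neighbourhood $V$ of the identity in $G$. By
Baire's theorem, one of the sets $yQ$ contains a non-empty relatively open
subset $W$ of $X$. For the corresponding $F$ and $V$, injectivity gives
\begin{equation}\label{local}
w\in W,\quad g\in V,\quad wg\in W\quad\Longrightarrow\quad g\in F.
\end{equation}
Since $X$ is invariant under $A$, it follows that $F$ contains a
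neighbourhood of the identity in $A$. So $F$ contains $A$.

Fix $j\ne k$, and take $z,\xi',\xi''$ as in Lemma \ref{pairs}. Let $W_0$ be a
non-empty open subset of $X$ whose closure lies in $W$. As $X$ is compact and
minimal, finitely many translates of $W_0$ by elements of $A$ cover $X$. So
there is a sequence $(a_r)$ in $A$ such that $za_r\in W_0$ for all $r$, and
such that $g_r=a_r^{-1}u(\xi')a_r$ tends to the identity. The points
$za_rg_r=z\,u(\xi')a_r$ lie in $X$, and hence in $W$ when $r$ is large. By
\eqref{local}, we then have $g_r\in F$.

Conjugating by $A$ and taking inverses, we deduce that $F$ contains
$u(\R\xi')$. For the same reason it contains $u(\R\xi'')$, and therefore
$u(\C)$. Since $j$ and $k$ are arbitrary, $F$ contains all elementary
matrices. Thus $F=G$, a contradiction.

It remains to pass from $\Lambda$ to $\Gamma$. The conclusion of the theorem
is unchanged by conjugation of the lattice. By Lemma \ref{group}, it is
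enough to check that it passes in both directions along a finite covering
$\Gamma_1\backslash G\to\Gamma_2\backslash G$. The image of a compact minimal
set is a compact minimal set, and the inverse image of a compact minimal set
contains one which maps onto it. Moreover, the image of an orbit of a
subgroup is an orbit, and the inverse image of an orbit is a finite union of
orbits of the same subgroup. The assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
Let $X$ be as in Theorem \ref{minimal}. Since $A$ is abelian and $X$ is
compact, there is an $A$-invariant ergodic probability measure $\nu$ on $X$.
By minimality, its support is all of $X$. If $\nu$ were homogeneous, then $X$
would be an orbit of a closed subgroup. By Theorem \ref{minimal} this
subgroup would be $G$, which is impossible since $\Gamma\backslash G$ is not
compact.

Now let $z\in X$, and let $F$ be a closed subgroup containing $A$ such that
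$zF$ is closed. Then $zF$ contains the closure of $zA$, which is $X$. So
$F=G$. Finally, each proper closed normal subgroup of $G$ is finite, so the
image of $A$ in a quotient of $G$ has dimension $0$ or $n-1\ge2$. This
excludes (b).
\end{proof}

\end{document}
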